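\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Hom}{Hom}

\title{Linear Relations and Quasihomomorphisms\\ in the Rank Metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A matrix-valued function $f$ on an abelian group is an \textit{$r$-quasihomomorphism} if
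$f(x+y)-f(x)-f(y)$ always has rank at most $r$. Kazhdan and Ziegler asked whether such a function
must differ from a homomorphism by a rank bounded independently of the size of the matrices. The
question has been open even for the integers and complex matrices. We prove the bound $Cr$, with $C$
an absolute constant, for all finitely generated abelian groups over all fields, and for all abelian
groups over finite fields. We correct $f$ by taking medians in a space of linear relations. Addition
is not compatible with medians, and we control the discrepancy by recording an \textit{excess},
loosely analogous to the one which Li-Bland and Weinstein used to make the composition of linear canonical
relations continuous.
\end{abstract}

\section{Introduction}

A stability problem asks whether an approximate solution of a functional equation lies near an exact
one. The model result is that of Hyers~\cite{Hy}, for approximately additive maps between Banach
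spaces. Its proof divides $f(2^nx)$ by $2^n$, so that the errors become small. When the values are
matrices and errors are measured by rank, division makes nothing smaller, and averaging can make an
error much larger.

Kazhdan and Ziegler~\cite{KZ} posed the problem in this algebraic setting. Let $\Gamma$ be an abelian
group, let $U$ and $V$ be vector spaces over a field $k$, and let $f$ map $\Gamma$ to the space
$\Hom(U,V)$ of linear maps $U\to V$. We write
\[
\partial f(x,y)=f(x+y)-f(x)-f(y)
\]
and call $f$ an \textit{$r$-quasihomomorphism} if $\rk\partial f(x,y)\le r$ for all $x$ and $y$. The
problem is to find a homomorphism $\chi$ for which $\rk(f(x)-\chi(x))$ is bounded independently of
$x$, $U$, and $V$.\footnote{The uniformity in $x$ distinguishes this problem from the rank-stability
of finite presentations, which is studied in~\cite{BBG} and~\cite{EG}.}

Using the inverse theorem for the Gowers norms, Kazhdan and Ziegler proved that such a bound exists
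when $k$ is finite and $\Gamma$ is a vector space over $k$. They left open the case $\Gamma=\Z$,
$k=\mathbb C$, where repeated doubling shows only that $f(x)-xf(1)$ has rank $O(r\log|x|)$. Draisma,
Eggermont, Seynnaeve, Tairi, and Ventura~\cite{DESTV} settled this case for diagonal matrices, and
Seynnaeve, Tairi, and Vargas~\cite{STV} settled it for symmetric matrices with $r=1$. We know of no
earlier answer for general matrices.

The main result of this paper, Theorem~\ref{thm-main}, provides a homomorphism with
\[
\rk(f(x)-\chi(x))\le Cr\qquad\text{for all }x\in\Gamma,
\]
where $C$ depends on neither the group, the field, nor the size of the matrices. It applies whenever
$\Gamma$ is finitely generated or $k$ is finite. In the remaining cases, we obtain the same bound with
$\chi$ defined over an extension of $k$. Thus the question for the integers has a positive answer, and
the finite field theorem for matrices holds with a bound which is linear in $r$ and uniform in the
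field. Linear dependence is the best possible, as a constant function of rank $r$ shows.

The proof begins with self-correction, in the manner of Blum, Luby, and Rubinfeld~\cite{BLR}: one would
like to replace $f(x)$ by the usual value of $f(x+y)-f(y)$ as $y$ varies. For diagonal matrices one can
vote entry by entry, and Becker and Chapman~\cite{BC} have obtained linear bounds in the related
setting of permutations. General matrices offer no preferred entries on which to vote. We take instead
a median of the graphs of these differences in a Grassmannian. Such a median is a linear relation, and
it need not be the graph of a map.

This brings us to a difficulty studied by Li-Bland and Weinstein~\cite{LW}, building on work of
Sabot~\cite{Sa}. Operations on linear relations do not commute with limits when transversality fails.
The remedy in~\cite{LW} is to keep the nontransversal compositions and to carry along their
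\textit{excess}, which bounds the jump in a discrete metric on the Grassmannian. We borrow
the metric and the principle that reductions do not increase distances. In a loose analogy, our limits are
medians, and our excess is a subspace attached to each finite set $J\subset\Gamma$. Although it
contains contributions from all triples in $J$, its dimension is only $O(r|J|)$.

In an abelian group, this linear growth allows us to remove the excess, first in the target and then
in the source. The two removals change $f$ by rank $O(r)$ and replace $r$ by $r/2$, so the theorem
follows by summing a geometric series. Apart from linear algebra, we use only the existence of
invariant means on abelian groups, ultrapowers of fields, and the Hilbert basis theorem.

\section{Medians of linear relations}

Vector spaces are finite-dimensional over $k$ unless we say otherwise, and $N^\circ$ denotes the
annihilator of a subspace $N$. A \textit{linear relation} is a subspace $L\subseteq V\times U$, and its
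projection to $U$ is its domain, $\dom L$. A map $A\in\Hom(U,V)$ gives the relation
$\gamma_A=\{(Au,u)\}$. The \textit{adjoint} of $L$ is
\[
L^*=\{(\xi,\alpha)\in U^*\times V^*\mid \xi(u)=\alpha(v)\text{ for all }(v,u)\in L\}.
\]
We have $(\gamma_A)^*=\gamma_{A^*}$ and
\begin{equation}\label{eq-dom}
(\dom L)^\circ=\{\xi\mid(\xi,0)\in L^*\}.
\end{equation}

The subspaces of any vector space $X$ form a metric space, with
\[
d(L,L')=\dim L+\dim L'-2\dim(L\cap L').
\]
This is the metric of~\cite[Section~8]{LW}, applied to the Lagrangian subspaces $L\times L^\circ$ of
$X\times X^*$. Passage to the adjoint is a bijective isometry, and
$d(\gamma_A,\gamma_B)=2\rk(A-B)$.

By a \textit{mean} on a set $\Omega$, we understand a positive linear functional $\E$ on the bounded
real functions on $\Omega$, with $\E1=1$.

\begin{Definition}
Let $G$ be a family of subspaces of $X$, indexed by a set with a mean $\E$. A \textit{median} of $G$
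is a subspace $L$ such that $\E\,d(L,G)\le\E\,d(L',G)+\frac13$ for every subspace $L'$.
\end{Definition}

The tolerance $\frac13$ makes the existence of medians obvious. If $L$ is a median of a family $G$ of
relations, then $L^*$ is a median of $G^*$.

\begin{Example}
Let $G$ be uniformly distributed on the graphs of $n\ge4$ distinct maps $k\to k$. Every line in
$k^2$ has mean distance at least $2-2/n$ from $G$, whereas $\{0\}$ and $k^2$ have mean distance $1$.
Hence no median of $G$ is a graph.
\end{Example}

What we gain by admitting relations is the following estimate. Its constant does not depend on the
number of medians involved, and no independence among the families is assumed.

\begin{Proposition}\label{prop-median}
For $i=1,\ldots,m$, let $L_i$ be a median of a family $G_i$ of subspaces of $X_i$, all the families
being indexed by the same set with the same mean. For any linear maps $\pi_i\colon X_i\to X$,
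\[
\dim\sum_i\pi_i(L_i)\le 3\,\E\dim\sum_i\pi_i(G_i).
\]
\end{Proposition}

\begin{proof}
Consider first one median $L$ and one linear map $\pi$. For $L'=L\cap\ker\pi$ we have
\[
d(L',G)-d(L,G)=2\dim\pi(L\cap G)-\dim\pi(L),
\]
and the mean of this difference is at least $-\frac13$. Since $\dim\pi(L)$ is an integer,
\begin{equation}\label{eq-span}
\dim\pi(L)\le3\,\E\dim\pi(L\cap G).
\end{equation}

Now put $Z_i=\pi_1(L_1)+\dots+\pi_i(L_i)$, with $Z_0=0$, and $B=\sum_i\pi_i(G_i)$. Let $\bar\pi_i$ be
$\pi_i$ followed by the projection to $X/Z_{i-1}$. The image of $B\cap Z_i$ in this quotient contains
$\bar\pi_i(L_i\cap G_i)$, so $\dim B\ge\sum_i\dim\bar\pi_i(L_i\cap G_i)$. By~\eqref{eq-span}, the mean
of the $i$th term is at least $\frac13\dim(Z_i/Z_{i-1})$. Summing over $i$ gives the result.
\end{proof}

\begin{Remark}
Proposition~\ref{prop-median} plays for medians the part which the refined Sabot inequality
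of~\cite[Section~8]{LW} plays for topological limits. Each bounds the discrepancy created by applying
a linear operation after taking the limit.
\end{Remark}

\section{Excess systems}

From now on, $\Gamma$ is an abelian group. We write $\tau(x,y)=\{0,x,x+y\}$.

\begin{Definition}
An \textit{excess system} of \textit{rate} $D$ in $V$ assigns a subspace $M(J)\subseteq V$ to each
finite set $J\subseteq\Gamma$, in such a way that:
\begin{enumerate}\itemsep=0pt
\item $M(J)\subseteq M(J')$ whenever $J\subseteq J'$.
\item $M(J+g)=M(J)$ for all $g\in\Gamma$.
\item $\dim M(J)\le D|J|$.
\end{enumerate}
Given $f\colon\Gamma\to\Hom(U,V)$ and excess systems $M$ in $V$ and $M'$ in $U^*$, the
\textit{residual rank} $\res(f;M,M')(x,y)$ is the rank of the bilinear form
\[
(\alpha,u)\mapsto\alpha(\partial f(x,y)u)\qquad\text{on}\qquad
M(\tau(x,y))^\circ\times M'(\tau(x,y))^\circ.
\]
\end{Definition}

Equivalently, the residual rank is the dimension of $\partial f(x,y)\big(M'(\tau(x,y))^\circ\big)$
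modulo $M(\tau(x,y))$. Note that
\begin{equation}\label{eq-transpose}
\res(f;0,0)=\rk\partial f,\qquad \res(f;M,M')=\res(f^*;M',M),
\end{equation}
where $f^*(x)=f(x)^*$.

\begin{Example}\label{ex-square}
Let $\Gamma=\Z^n$, $U=V=k^n$, and $f(x)=xx^T$, so that $\partial f(x,y)=xy^T+yx^T$. The spaces $M(J)$
spanned by the differences of elements of $J$ form an excess system of rate $1$, and
$\res(f;M,0)=0$.
\end{Example}

Every quasihomomorphism is close to one whose failure of additivity is accounted for in this way.

\begin{Theorem}\label{thm-excess}
Let $f$ be an $r$-quasihomomorphism, with $r\ge1$. There exist a map $h$, with
$\rk(f(x)-h(x))\le5r$ for all $x$, and excess systems $M$ and $M'$ of rate $3r$, such that
$\res(h;M,M')=0$ everywhere.
\end{Theorem}

\begin{proof}
Fix a translation-invariant mean on $\Gamma$. For each $x$, choose a median $L(x)$ of the family
$y\mapsto\gamma_{f(x+y)-f(y)}$. All members of this family are within $2r$ of $\gamma_{f(x)}$, so the
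triangle inequality gives $d(L(x),\gamma_{f(x)})\le4r+\frac13\le5r$. Thus $L(x)\cap\gamma_{f(x)}$ is the
graph of the restriction of $f(x)$ to a subspace of codimension at most $5r$. Extend this restriction
to a linear map on $\dom L(x)$ whose graph lies in $L(x)$, and then arbitrarily to a linear map $h(x)$
on $U$. Then $\rk(f(x)-h(x))\le5r$.

For $a,b\in\Gamma$, write $L_{ab}=L(b-a)$ and $h_{ab}=h(b-a)$. Define
\begin{align*}
M(J)&=\sum_{a,b,c\in J}(h_{ac}-h_{ab}-h_{bc})\big(\dom L_{ab}\cap\dom L_{bc}\cap\dom L_{ac}\big),\\
M'(J)&=\sum_{a,b\in J}(\dom L_{ab})^\circ.
\end{align*}
These assignments are monotone and translation-invariant. The term with $(a,b,c)=(0,x,x+y)$ shows
that the residual rank vanishes. It remains to bound the dimensions.

For $j\in\Gamma$, put $P^j_{ab}=f(j-a)-f(j-b)$. By invariance of the mean, $L_{ab}$ is a median of the
graphs of the maps $P^j_{ab}$ as $j$ varies. We have the identities
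\begin{equation}\label{eq-flat}
P^j_{ac}=P^j_{ab}+P^j_{bc},\qquad P^j_{ab}-P^0_{ab}=\partial f(-a,j)-\partial f(-b,j).
\end{equation}
Let $\pi_{ab}(v,u)=v-P^0_{ab}u$. By the first identity,
\[
(h_{ac}-h_{ab}-h_{bc})u=\pi_{ac}(h_{ac}u,u)-\pi_{ab}(h_{ab}u,u)-\pi_{bc}(h_{bc}u,u),
\]
so $M(J)\subseteq\sum_{a,b\in J}\pi_{ab}(L_{ab})$. By the second, for every $j$,
\[
\sum_{a,b\in J}\pi_{ab}\big(\gamma_{P^j_{ab}}\big)\subseteq\sum_{a\in J}\im\partial f(-a,j),
\]
and the right hand side has dimension at most $r|J|$. Proposition~\ref{prop-median} now gives
$\dim M(J)\le3r|J|$.

For $M'$ we use $\pi'_{ab}(\xi,\alpha)=\xi-(P^0_{ab})^*\alpha$. By~\eqref{eq-dom},
$M'(J)\subseteq\sum_{a,b\in J}\pi'_{ab}(L_{ab}^*)$. For each $j$, the maps $\pi'_{ab}$ send the graphs
of the $(P^j_{ab})^*$ into $\sum_{a\in J}\im\partial f(-a,j)^*$, so the same proposition gives
$\dim M'(J)\le3r|J|$.
\end{proof}

\section{Almost inclusions}

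We have no further need of invariant means. Random objects will be defined on finite probability
spaces, and $\E$ will denote expectation.

\begin{Definition}
For random subspaces $X$ and $Y$ of $V$, we write $X\le_sY$ if $\E\dim\big((X+Y)/Y\big)\le s$.
\end{Definition}

The following rules are one-sided forms of the fact, proved for Lagrangian subspaces
in~\cite[Section~8]{LW}, that reduction does not increase distance. We will use them without comment.

\begin{Lemma}
Suppose that $X\le_sY$. Then $\pi X\le_s\pi Y$ for any random linear map $\pi$. If $Y\le_tZ$, then
$X\le_{s+t}Z$. If $X'\le_tY'$, then $X+X'\le_{s+t}Y+Y'$ and $X\cap X'\le_{s+t}Y\cap Y'$.
\end{Lemma}

\begin{proof}
The relation $X\le_sY$ says that $X\subseteq Y+N$ for a random subspace $N$ with $\E\dim N\le s$. This
gives all the rules but the last. For that one, the natural map from $X\cap X'$ to
$(X+Y)/Y\times(X'+Y')/Y'$ has its kernel in $Y\cap Y'$.
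\end{proof}

Next we separate from a random subspace the part which is confined to a small fixed space. This is
the extremal construction familiar from Harder--Narasimhan filtrations~\cite{HN}; related arguments for
almost invariant subspaces appear in~\cite{KP} and~\cite{Wa}.

\begin{Lemma}\label{lemma-core}
Let $R$ be a random subspace of $V$, and let $\eta>0$. There is a fixed subspace $K$, with
$\dim K\le\eta^{-1}\E\dim R$, such that the image $\bar R$ of $R$ in $V/K$ satisfies
$\E\dim(\bar R\cap Z)\le\eta\dim Z$ for every fixed subspace $Z\subseteq V/K$.
\end{Lemma}

\begin{proof}
The function $K\mapsto\E\dim(R\cap K)-\eta\dim K$ takes finitely many values. Choose $K$ to maximize
it. Comparison with the zero subspace bounds $\dim K$. If $Z=K'/K$, then
$\dim(\bar R\cap Z)=\dim(R\cap K')-\dim(R\cap K)$, and comparison with $K'$ gives the other assertion.
\end{proof}

Linear growth enters through the next lemma, whose proof is a pigeonhole argument over scales. It
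produces a space $S_b$ attached to a random point $b$ which, when $b$ is moved by $g$, changes
essentially within a space depending on $g$ alone.

\begin{Lemma}\label{lemma-move}
Let $M$ be an excess system of rate $D>0$, let $b$ be a random element of $\Gamma$, and let
$\delta>0$. Put $m=\lceil2D/\delta\rceil$ and $B=2\cdot5^mD$. There are subspaces $S_g$ and $Y_g$ of
dimension at most $B$, indexed by $g\in\Gamma$, such that for every fixed $g$,
\begin{equation}\label{eq-move}
S_{b+g}+M(\{0,g,b\})+M(\{0,g,b+g\})\ \le_\delta\ S_b+Y_g.
\end{equation}
\end{Lemma}

\begin{proof}
Let $\ell=5^m$. For $A\subseteq\Gamma$ with $|A|\le\ell$, define
\[
e(A)=\min_{\dim Y\le B}\E\dim\big((M(A\cup\{b\})+Y)/Y\big).
\]
These expectations take finitely many values, so all the extrema in this proof are attained.

We claim that $e(A)\le2D$. Let $b_1,\ldots,b_\ell$ be independent copies of $b$. The spaces
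$M(A\cup\{b_1,\ldots,b_j\})$ increase with $j$ and have dimension at most $2\ell D=B$. For some $j$, the
expected increase in dimension at the $j$th step is therefore at most $2D$. Fixing suitable values of
$b_1,\ldots,b_{j-1}$ and taking $Y=M(A\cup\{b_1,\ldots,b_{j-1}\})$ proves the claim.

Let $s_i$ be the maximum of $e(A)$ over $|A|\le5^i$. Since $0\le s_0\le\dots\le s_m\le2D$, there is an
$i<m$ with $s_{i+1}-s_i\le\delta$. Choose $A$ with $|A|\le5^i$ and $e(A)=s_i$, and set
$S_g=M(A\cup\{g\})$. For each $g$, the set
\[
A_g=A\cup(A-g)\cup\{0,g,-g\}
\]
has at most $5^{i+1}$ elements. Let $Y_g$ attain $e(A_g)$. Modulo $Y_g$, the space $M(A_g\cup\{b\})$ has
expected dimension at most $s_{i+1}$, while its subspace $S_b$ has expected dimension at least $s_i$.
Hence $M(A_g\cup\{b\})\le_\delta S_b+Y_g$. By translation invariance, $S_{b+g}=M((A-g)\cup\{b\})$ and
$M(\{0,g,b+g\})=M(\{-g,0,b\})$, so the left hand side of~\eqref{eq-move} lies in $M(A_g\cup\{b\})$.
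\end{proof}

We will want to replace $b$ by its translates. Say that $b$ is \textit{$\theta$-invariant} under a
finite set $F\subseteq\Gamma$ if $|\E\phi(b+g)-\E\phi(b)|\le\theta$ for all $g\in F$ and all
$\phi\colon\Gamma\to[0,1]$. Such random elements exist for every $\theta>0$: take $\sum_{g\in F}n_gg$,
with the $n_g$ independent and uniform in a long interval of integers.

\section{Removing the excess on one side}

Given an excess system $M'$ of rate $D$ and an element $b\in\Gamma$, we define an excess system of
rate $4D$ by
\[
M'_b(J)=M'(J+\{0,b\})+M'\big({-}(J+\{0,b\})\big).
\]
The next result trades the pair $(M,M')$ for a pair $(0,M'_b)$. Since $M'_b$ is zero when $M'$ is, a
second application, to the transpose, will remove both systems. Fix $n\ge\max(1,\dim U,\dim V)$.

\begin{Proposition}\label{prop-remove}
Let $f\colon\Gamma\to\Hom(U,V)$ be any map, let $M$ and $M'$ be excess systems of rate $D>0$ in $V$ and
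$U^*$, and let $\delta>0$. Let $x$, $y$, $b$ be independent random elements of $\Gamma$, with $b$
$(\delta/n)$-invariant under all values of $x$, $y$, and $x+y$. Suppose that $\res(f;M,M')$ has
expectation at most $\delta$ at each of the pairs
\[
(x,y),\qquad(x,b),\qquad(y,b),\qquad(x+y,b).
\]
Then there exist a map $\hat f$ and an element $b_0\in\Gamma$ such that
\[
\E\res(\hat f;0,M'_{b_0})(x,y)\le27\delta
\qquad\text{and}\qquad
\rk(\hat f(g)-f(g))\le cD\quad\text{for all }g,
\]
where $c$ depends only on $D/\delta$.
\end{Proposition}

\begin{proof}
Take $B$, $S_g$, and $Y_g$ from Lemma~\ref{lemma-move}. For each $g$ and each value of $b$, choose a
complement of $Y_g\cap S_{b+g}$ in $Y_g$, and a projection $p_{g,b}$ of $V$ onto it which vanishes on
$S_{b+g}$. Then
\begin{equation}\label{eq-proj}
\im p_{g,b}\subseteq Y_g,\qquad(1-p_{g,b})(S_{b+g}+Y_g)=S_{b+g}.
\end{equation}
Our candidate for the corrected map is
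\[
f_b(g)=f(g)+p_{g,b}\,\partial f(g,b).
\]
It agrees with $f(g)$ modulo $Y_g$. Its difference from $f(b+g)-f(b)$ is
\[
\epsilon_g=f_b(g)-f(b+g)+f(b)=-(1-p_{g,b})\,\partial f(g,b).
\]

We restrict all maps to the random subspace $U_0=M'_b(\tau(x,y))^\circ$ of $U$. Consider the four
pairs in the statement, together with $(x,b+y)$ and $(y,b+x)$. For each such pair $(g,g')$, the set
$\tau(g,g')$ is a translate of a subset of $\tau(x,y)+\{0,b\}$ or of its negative. This is immediate
except in the cases
\[
\tau(y,b)=\{x,x+y,x+y+b\}-x,\qquad \tau(y,b+x)=(x+y+b)-\{0,x+b,x+y+b\}.
\]
Thus $U_0\subseteq M'(\tau(g,g'))^\circ$. Replacing $b$ by $b+x$, $b+y$, or $b+x+y$ changes any expected
dimension by at most $\delta$, so the hypothesis gives
\begin{equation}\label{eq-hyp}
\partial f(g,g')U_0\ \le_s\ M(\tau(g,g')),
\end{equation}
with $s=\delta$ for the first four pairs and $s=2\delta$ for the other two.

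Let $g$ be $x$, $y$, or $x+y$. The middle term of~\eqref{eq-move}, with $b+g$ in place of $b$, gives
$M(\tau(g,b))\le_{2\delta}S_{b+g}+Y_g$. Together with~\eqref{eq-proj} and~\eqref{eq-hyp}, this yields
\begin{equation}\label{eq-eps}
\epsilon_gU_0\ \le_{3\delta}\ S_{b+g}.
\end{equation}

We now locate the space $I=\partial f_b(x,y)U_0$ in three ways. First,
\[
\partial f_b(x,y)=\partial f(y,b+x)+\epsilon_{x+y}-\epsilon_x-\big(f_b(y)-f(y)\big).
\]
By~\eqref{eq-hyp} and~\eqref{eq-eps}, followed by~\eqref{eq-move} with $g=y$ and $b+x$ in place of $b$,
\[
I\ \le_{8\delta}\ M(\tau(y,b+x))+S_{b+x+y}+S_{b+x}+Y_y\ \le_{2\delta}\ S_{b+x}+Y_y.
\]
Second, since $\Gamma$ is abelian, the same calculation applies with $x$ and $y$ exchanged. Third,
$\partial f_b(x,y)$ agrees with $\partial f(x,y)$ modulo $Y_x+Y_y+Y_{x+y}$. Altogether,
\begin{equation}\label{eq-three}
I\le_{10\delta}S_{b+x}+Y_y,\qquad I\le_{10\delta}S_{b+y}+Y_x,\qquad I\le_\delta Z,
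\end{equation}
where $Z=M(\tau(x,y))+Y_x+Y_y+Y_{x+y}$. The space $Z$ does not depend on $b$, and its dimension is at
most $3D+3B\le4B$.

Apply Lemma~\ref{lemma-core} to $R=S_b+Y_y$ with $\eta=\delta/(4B)$. It gives a subspace $K$ of
dimension at most $8B^2/\delta$, and we use bars for images in $V/K$. Each of $\bar S_b$ and $\bar Y_y$
meets any fixed subspace of dimension at most $4B$ in expected dimension at most $\delta$. Conditioning
on $x$ and $y$ and translating $b$, we find that $\bar S_{b+x}\cap\bar Z$ and $\bar S_{b+y}\cap\bar Z$
have expected dimension at most $2\delta$. Conditioning on $x$, we find
$\E\dim(\bar Y_x\cap\bar Y_y)\le\delta$. Since $Y_y\subseteq Z$, \eqref{eq-three} gives
\[
\bar I\ \le_{11\delta}\ (\bar S_{b+x}+\bar Y_y)\cap\bar Z
=(\bar S_{b+x}\cap\bar Z)+\bar Y_y\ \le_{2\delta}\ \bar Y_y,
\]
and likewise $\bar I\le_{13\delta}\bar Y_x$. Hence $\bar I\le_{26\delta}\bar Y_x\cap\bar Y_y$, and
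$\E\dim\bar I\le27\delta$.

Fix a value $b_0$ of $b$ for which the conditional expectation of $\dim\bar I$ is at most $27\delta$.
Let $q$ be a projection of $V$ with kernel $K$, and put $\hat f=qf_{b_0}$. The residual rank in the
statement is exactly $\dim\bar I$, and $\rk(\hat f(g)-f(g))\le B+8B^2/\delta$. This bound has the
required form, because $B/D$ depends only on $D/\delta$.
\end{proof}

\begin{Example}
In Example~\ref{ex-square}, the inclusion~\eqref{eq-move} holds exactly if both $S_g$ and $Y_g$ are
the span of $g$. When $g$ and $b$ are linearly independent, $p_{g,b}$ fixes $g$ and sends $b$ to $-g$.
Then $f_b(g)=gg^T+gb^T-gg^T=gb^T$, which is additive in $g$.
\end{Example}

\section{Quasihomomorphisms of abelian groups}

To iterate our construction, we must return from bounds in expectation to bounds at every point. This
is done by the standard self-correction argument of~\cite{BLR}. We write
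$\Delta_gf(y)=f(y+g)-f(y)$.

\begin{Lemma}\label{lemma-correct}
Let $F\subseteq\Gamma$ be finite, and let $x$ and $y$ be independent and $\theta$-invariant under
$F'=F\cup(F+F)$. Suppose that $\E\rk\partial f(x,y)\le\rho$. There are elements $x_g\in\Gamma$, for
$g\in F'$, such that $f'(g)=\Delta_gf(x_g)$ satisfies
\[
\E\rk\big(f'(g)-\Delta_gf(y)\big)\le2\rho+2n\theta,
\]
and $\rk\partial f'(g,g')\le6\rho+7n\theta$ for all $g,g'\in F$.
\end{Lemma}

\begin{proof}
The difference $\Delta_gf(y)-\Delta_gf(x)=\partial f(x+g,y)-\partial f(x,y+g)$ has expected rank at most
$2\rho+2n\theta$. A suitable value $x_g$ of $x$ gives the first assertion. For the second, apply the
first to the three terms of the identity $\Delta_{g+g'}f(y)=\Delta_gf(y+g')+\Delta_{g'}f(y)$. The
translation of $y$ by $g'$ costs a further $n\theta$.
\end{proof}

\begin{Proposition}\label{prop-half}
There is an absolute constant $C_0$ with the following property. If $f$ is an $r$-quasihomomorphism,
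with $r\ge1$, and $F\subseteq\Gamma$ is finite, there is a map $f'$ such that
$\rk(f(g)-f'(g))\le C_0r$ for all $g\in\Gamma$ and $\rk\partial f'\le r/2$ on $F\times F$.
\end{Proposition}

\begin{proof}
Put $\delta_2=r/400$, $\delta_1=\delta_2/108$, and $\theta=\delta_1/n$. Choose independent random
elements in the following order.
\begin{enumerate}\itemsep=0pt
\item The elements $x$ and $y$ have the same distribution and are $\theta$-invariant under
$F'=F\cup(F+F)$.
\item The element $b_2$ is $\theta$-invariant under the values of $x$, $y$, and $x+y$.
\item The distribution of $\tilde x$ is the average of those of $x$ and $x+y$, and the distribution of
$\tilde y$ is the average of those of $y$ and $b_2$.
\item The element $b_1$ is $\theta$-invariant under the values of $\tilde x$, $\tilde y$, and
$\tilde x+\tilde y$.
\end{enumerate}

Take $h$, $M$, and $M'$ from Theorem~\ref{thm-excess}. Their residual rank vanishes everywhere, so
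Proposition~\ref{prop-remove} applies with $D=3r$, tolerance $\delta_1$, and the random elements
$\tilde x$, $\tilde y$, $b_1$. It gives a map $f_1$ and an excess system $N$ of rate $12r$ in $U^*$, with
\[
\E\res(f_1;0,N)(\tilde x,\tilde y)\le27\delta_1.
\]
The distribution of each of $(x,y)$, $(x,b_2)$, $(y,b_2)$, and $(x+y,b_2)$ is bounded by four times that
of $(\tilde x,\tilde y)$. The expected residual rank at each of these pairs is therefore at most
$108\delta_1=\delta_2$.

By~\eqref{eq-transpose}, we may now apply Proposition~\ref{prop-remove} to $f_1^*$ and the systems
$(N,0)$, with $D=12r$, tolerance $\delta_2$, and the random elements $x$, $y$, $b_2$. Transposing back,
we obtain a map $f_2$ with $\E\rk\partial f_2(x,y)\le27\delta_2$. In both applications, the ratio
$D/\delta$ was an absolute constant. Hence $\rk(f-f_2)\le C_1r$ everywhere, with $C_1$ absolute.

Finally, Lemma~\ref{lemma-correct} gives $f'(g)=\Delta_gf_2(x_g)$ on $F'$, with
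$\rk\partial f'\le169\delta_2<r/2$ on $F\times F$. As $\Delta_gf(x_g)-f(g)$ has rank at most $r$, we have
$\rk(f(g)-f'(g))\le(2C_1+1)r$. Outside $F'$, set $f'=f$.
\end{proof}

We can now prove the main result.

\begin{Theorem}\label{thm-main}
There is an absolute constant $C$ with the following property. Let $\Gamma$ be an abelian group, let
$U$ and $V$ be finite-dimensional vector spaces over a field $k$, and let
$f\colon\Gamma\to\Hom(U,V)$ be an $r$-quasihomomorphism. If $\Gamma$ is finitely generated or $k$ is
finite, there is a homomorphism $\chi\colon\Gamma\to\Hom(U,V)$ such that
\[
\rk(f(x)-\chi(x))\le Cr\qquad\text{for all }x\in\Gamma.
\]
For arbitrary $\Gamma$ and $k$, such a homomorphism exists after an extension of scalars.
\end{Theorem}

\begin{proof}
We may assume that $r\ge1$, since otherwise $f$ is a homomorphism. Choose bases, and let $f'_F$ be the
map given by Proposition~\ref{prop-half} for the finite set $F$. Take an ultrafilter on the set of
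finite subsets of $\Gamma$ which contains $\{F\mid x\in F\}$ for every $x$, and let $k_1$ be the
corresponding ultrapower of $k$. The family $(f'_F(x))_F$ defines a matrix $f^{(1)}(x)$ over $k_1$. Rank
bounds are expressed by the vanishing of finitely many minors, so $f^{(1)}$ is an
$(r/2)$-quasihomomorphism on all of $\Gamma$, and $\rk(f-f^{(1)})\le C_0r$ everywhere.

Repeat this over $k_1$, and continue until $r/2^m<1$. We reach a homomorphism $\chi$ over an iterated
ultrapower $k_m$ of $k$, with
\[
\rk(f(x)-\chi(x))\le C_0\big(r+\tfrac r2+\tfrac r4+\cdots\big)=2C_0r.
\]
This proves the last assertion with $C=2C_0$. If $k$ is finite, then $k_m=k$.

If $\Gamma$ is finitely generated, regard the entries of the values of $\chi$ on the generators as
unknowns. The relations of $\Gamma$ and the bounds $\rk(f(x)-\chi(x))\le Cr$ are polynomial equations
over $k$ in these finitely many unknowns. By the Hilbert basis theorem, they are equivalent to a finite
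subsystem. A finite system which has a solution in an ultrapower of a field has one in the field
itself, so there is a solution over $k$.
\end{proof}

Kazhdan and Ziegler allow infinite-dimensional spaces. In the two cases singled out in the
introduction, this makes no difference.

\begin{Corollary}\label{cor-infinite}
Let $U$ and $V$ have arbitrary dimension, and let $f\colon\Gamma\to\Hom(U,V)$ be an
$r$-quasihomomorphism.
\begin{enumerate}\itemsep=0pt
\item[$(1)$] If $\Gamma=\Z$, then $\rk(f(x)-xf(1))\le2Cr$ for all $x$, over any field.
\item[$(2)$] If $k$ is finite, there is a homomorphism $\chi$ with $\rk(f(x)-\chi(x))\le Cr$ for all
$x$.
\end{enumerate}
\end{Corollary}

\begin{proof}
View each $f(x)$ as a bilinear form on $V^*\times U$. Its rank is the supremum of the ranks of its
restrictions to pairs of finite-dimensional subspaces, and Theorem~\ref{thm-main} applies to each such
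pair. For (1), it then suffices to write $f(x)-xf(1)=(f-\chi)(x)-x(f-\chi)(1)$.

For (2), take the pointwise limit of the resulting homomorphisms along an ultrafilter refining the
directed set of pairs of subspaces. The limit exists because $k$ is finite. It is a homomorphism
$\Gamma\to\Hom(U,V^{**})$ within rank $Cr$ of $f$, and we compose it with a linear retraction
$V^{**}\to V$.
\end{proof}

Because the bound is linear, it also has a form for errors which are small only on average. In other
words, the linearity test of~\cite{BLR} remains sound, up to an absolute constant, in the rank metric.

\begin{Corollary}
Let $\Gamma$ be a finite abelian group, let $x$ and $y$ be independent and uniform in $\Gamma$, and let
$f$ be any matrix-valued function on $\Gamma$. There is a homomorphism $\chi$ with
\[
\E\rk(f(x)-\chi(x))\le(6C+3)\,\E\rk\partial f(x,y).
\]
\end{Corollary}

\begin{proof}
Let $\rho=\E\rk\partial f(x,y)$. Lemma~\ref{lemma-correct}, with $F=\Gamma$ and $\theta=0$, gives a
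$6\rho$-quasihomomorphism $f'$. Comparing both $f(x)$ and $f'(x)$ with $\Delta_xf(y)$ shows that
$\E\rk(f(x)-f'(x))\le3\rho$. Now apply Theorem~\ref{thm-main} to $f'$.
\end{proof}

\begin{Remark}
If $f$ takes values in symmetric matrices and the characteristic is not $2$, we may replace $\chi$ by
$\frac12(\chi+\chi^T)$. Thus Theorem~\ref{thm-main} holds for quadratic forms, with constant $2C$.
\end{Remark}

\section{Beyond abelian groups}

We end with some comments on the limits of the theorem. Commutativity gave us the second almost
inclusion in~\eqref{eq-three}, and it cannot be replaced by amenability. Consider the Heisenberg group
of triples $(p,q,z)$, with $p,q\in\Z^n$ and $z$ an integer $n\times n$ matrix, and with product
\[
(p,q,z)(p',q',z')=(p+p',\,q+q',\,z+z'+pq'^T).
\]
The function $f(p,q,z)=z$ is a $1$-quasihomomorphism. Every homomorphism to an abelian group vanishes at
$(0,0,1_n)$, which lies in the commutator subgroup. So $f$ is at distance $n$ from every homomorphism,
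and no constant serves for all nilpotent groups of class two.

Several questions remain.
\begin{itemize}\itemsep=0pt
\item Is the extension of scalars in Theorem~\ref{thm-main} ever needed? We have not excluded this when
$k$ is infinite and $\Gamma$ is not finitely generated.

\item What is the best value of $C$? Ours is enormous, because of the factor $5^m$ in
Lemma~\ref{lemma-move}.

\item The Heisenberg example is a corner of an exact representation on
$k^n\oplus k\oplus k^n$. Is every quasihomomorphism of an amenable group close to the corner of a
representation on $V\oplus H\oplus U$, with $\dim H=O(r)$? The number $\dim H$ would then be an index in
the spirit of~\cite{LW}, recording the excess which cannot be removed.

\item Kazhdan and Ziegler also consider polynomials of higher degree, with a corresponding notion of
rank. Is there a linear bound in that setting? Our medians use the graph of a matrix, and we do not
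know what should replace it.
\end{itemize}

\end{document}
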